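\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\HFD}{H_{\mathrm{FD}}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem{example}{Example}
\title[Shalom's Property]{Shalom's Property for the Planar Lamplighter and Other Solvable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Shalom's property $\HFD$ holds for the lamplighter group over $\Z$ and fails over $\Z^d$ for $d\geq3$. We show that it holds over $\Z^2$, and for every Liouville solvable group of finite Hirsch length. We decide the property for all linear and metabelian Liouville groups. An exact threshold in a family of finitely presented groups shows that an amenable group with $\HFD$ need not be Liouville. The proofs use Fourier analysis to turn cocycles into killed random walks.
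\end{abstract}
\maketitle

\section{Introduction}\label{S1}
The lamplighter group $L(d)=(\Z/2\Z)\wr\Z^d$ consists of pairs $(a,z)$, with $z\in\Z^d$ and $a:\Z^d\to\Z/2\Z$ finitely supported, multiplied by the rule
$$(a,z)(a',z')=(a+a'(\cdot-z),\,z+z').$$

Let $\pi$ be a unitary representation of a finitely generated group $G$ on a Hilbert space $\cH$. A \emph{cocycle} is a map $b:G\to\cH$ with
$$b(gh)=b(g)+\pi(g)b(h).$$
Equivalently, $\xi\mapsto\pi(g)\xi+b(g)$ is an action by affine isometries. The \emph{coboundaries} are the cocycles $g\mapsto\pi(g)\xi-\xi$. The reduced cohomology $\overline H^1(G,\pi)$ is the space of cocycles modulo pointwise limits of coboundaries. Call $\pi$ \emph{weakly mixing} if it has no nonzero finite dimensional subrepresentation. The group has \emph{property $\HFD$} if $\overline H^1(G,\pi)=0$ for every weakly mixing $\pi$.

Shalom \cite{Sh} introduced this property as a way of extracting algebraic information from the large scale geometry of an amenable group. He proved it for $L(1)$. It fails for $L(d)$ when $d\geq3$, and to our knowledge the case $d=2$ has remained open; see \cite{EO} and \cite{BZ}. We settle it as part of a general result.

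Throughout, $\mu$ is a symmetric probability on $G$ whose support is finite and generates $G$. A function is \emph{harmonic} if $f(g)=\sum_s\mu(s)f(gs)$ for all $g$. Call $G$ \emph{Liouville} if, for some such $\mu$, all bounded harmonic functions are constant.

\begin{theorem}\label{T1}
Let $G$ be finitely generated, virtually solvable and Liouville.
\begin{enumerate}
\item[(a)] $G$ fails $\HFD$ if and only if it has an affine isometric action with weakly mixing linear part in which some element acts as a nonzero translation.
\item[(b)] If $G$ has finite Hirsch length, then $G$ has $\HFD$.
\end{enumerate}
Moreover, $F\wr\Z^2$ has $\HFD$ for every finite group $F$.
\end{theorem}

For linear and metabelian groups there is an explicit test. Suppose that $N$ is a nilpotent normal subgroup of $G$, that $G_0\supseteq N$ has finite index in $G$, and that $Q=G_0/N$ is abelian. Metabelian groups have this form. So do finitely generated amenable linear groups, by the theorems of Tits and Malcev. Conjugation makes $N/[N,N]$ a finitely generated $\Z[Q]$-module. Let $\Sigma$ be the set of unitary characters of $Q$ which, extended linearly to $\Z[Q]$, vanish on the annihilator of this module.

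\begin{theorem}\label{T2}
A finitely generated Liouville group of this form has $\HFD$ if and only if $\Sigma$ is finite.
\end{theorem}

Without the Liouville property the answer is more delicate. For a prime $p$, set
$$M=\F_p[x_l^{\pm1},(1+x_l)^{-1}:1\leq l\leq d],\qquad B_d(p)=M\rtimes\Z^{2d},$$
where $z=(i_1,j_1,\dots,i_d,j_d)$ acts as multiplication by $\lambda^z=\prod_lx_l^{i_l}(1+x_l)^{j_l}$. These finitely presented metabelian groups come from a construction of Baumslag \cite{Ba2}. For $d\geq3$ they have nonconstant bounded harmonic functions for every $\mu$.

\begin{theorem}\label{T3}
$B_d(p)$ has $\HFD$ if and only if
\begin{equation}\label{threshold}
\left(\frac{2p}{p+1}\right)^d<p^2.
\end{equation}
\end{theorem}

Thus $B_d(2)$ has the property exactly for $d\leq4$, and $B_d(3)$ exactly for $d\leq5$. We know of no earlier amenable group with $\HFD$ which is not Liouville.

The starting point is an idea of Bump, Diaconis, Hicks, Miclo and Widom \cite{BDHMW}. On the finite Heisenberg group, the Fourier transform of simple random walk at a character of an abelian normal subgroup is a transition matrix plus a diagonal matrix of cosines. They read it as a Markov chain with killing and bound it with a Dirichlet form. On an infinite group we ask whether the killing is certain. Let $A$ be an abelian normal subgroup of $G$. Say that a unitary character $\theta$ of $A$ \emph{survives} if there is a bounded harmonic function $f\not\equiv0$ with
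$$f(ag)=\theta(a)f(g),\qquad a\in A,\ g\in G.$$
The three theorems rest on the next one, which needs neither solvability nor amenability.

\begin{theorem}\label{T4}
Let $A$ be an abelian normal subgroup of a finitely generated group $G$. Suppose that, for some $\mu$, no nontrivial character of $A$ survives. Then $\overline H^1(G,\pi)=0$ for every unitary representation $\pi$ with no nonzero $A$-fixed vector.
\end{theorem}

Earlier work is reviewed in Section \ref{S2}. Section \ref{S3} sets up the Fourier transform and proves Theorems \ref{T1}, \ref{T2} and \ref{T3}, taking Theorem \ref{T4} and two facts about Pascal's triangle mod $p$ for granted. These are proved in Section \ref{S4}.

\section{Background and References}\label{S2}
\subsection{Shalom's Property}\label{S2.1}
We use two theorems from \cite{Sh}.
\begin{enumerate}
\item[(S1)] Among finitely generated amenable groups, $\HFD$ is invariant under quasi-isometry.
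\item[(S2)] An infinite finitely generated amenable group with $\HFD$ has a finite index subgroup which maps onto $\Z$.
\end{enumerate}
So whenever our theorems give $\HFD$ for an infinite group, every group quasi-isometric to it virtually maps onto $\Z$. Theorem \ref{T3} and (S1) also show that $B_5(2)$ and $B_5(3)$ are not quasi-isometric.

Shalom proved $\HFD$ for polycyclic groups, solvable Baumslag--Solitar groups and $L(1)$, and disproved it for $\Z\wr\Z$. Cornulier and Tessera \cite{CT} proved it for solvable groups of finite Pr\"ufer rank. Ozawa \cite{Oz} derived it directly from polynomial growth, which gave a new proof of Gromov's theorem. Erschler and Ozawa \cite{EO} proved it whenever the walk $X_n$ satisfies $\limsup_nP\{|X_n|\leq c\sqrt n\}>0$ for every $c>0$. This does not apply to $L(2)$, where $|X_n|$ is of order $n/\log n$. Brieussel and Zheng \cite{BZ} treated extensions by $\Z$ of locally normally finite groups.

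The Hirsch length of a virtually solvable group is the sum of the torsion-free ranks of the derived quotients of a solvable subgroup of finite index. Shalom suggested that a solvable group has $\HFD$ exactly when this number is finite. That is false in general; see \cite{BZ}, or take $L(3)$. Theorem \ref{T1} shows that finite Hirsch length is sufficient for Liouville groups. Example \ref{E2} shows that it is not necessary, even for torsion-free finitely presented metabelian groups.

\subsection{Bounded Harmonic Functions}\label{S2.2}
The basic reference is \cite{KV}. Liouville groups are amenable and their quotients are Liouville. If $A$ is abelian and normal and $G/A$ is virtually $\Z^k$ with $k\leq2$, then $G$ is Liouville. Indeed, the walk keeps returning to $A$. A bounded harmonic function is therefore constant on $A$ by the Choquet--Deny theorem, and constant on $G$ by optional stopping. This covers $L(2)$ and all metabelian groups with two generators.

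Erschler and Frisch \cite{EF} give many more groups to which Theorems \ref{T1} and \ref{T2} apply. They include all finitely generated virtually solvable groups which are linear over a function field in two variables in characteristic $p$, or in one variable in characteristic zero. Their work also shows that $B_d(p)$ is not Liouville for $d\geq3$. A short proof is recalled in Section \ref{S3.4}.

\subsection{Sources of the Method}\label{S2.3}
Besides \cite{BDHMW}, we borrow several standard tools. Harmonic cocycles are used as in \cite{Oz} and \cite{EO}. The spectral description of cocycles on abelian groups is classical; see \cite{Gu}. Spectral measures on the dual of a normal subgroup are the usual route to relative property (T), as in \cite{Bu} and \cite{CT2}. Section \ref{S4.1} combines Doob's transform, the cutoff functions used to test recurrence of Dirichlet forms \cite{FOT}, and the fact that finite relative entropy gives absolute continuity.

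The arrays of Section \ref{S4.2} form Ledrappier's system \cite{Le} when $p=2$. The first step of Proposition \ref{P2} is close to weight bounds of Massey, Costello and Justesen \cite{MCJ} and of Yoshida \cite{Yo}.

\subsection{Further Questions}
We do not know whether a surviving nontrivial character of a metabelian group always produces reduced cohomology. Section \ref{S3.4} produces it from an invariant measure on a family of characters. The classification of metabelian groups which are not Liouville is therefore still incomplete.

\section{Representation Theory}\label{S3}
This section collects the formulas we need and then deduces Theorems \ref{T1}, \ref{T2} and \ref{T3} from the results of Section \ref{S4}.

\subsection{Harmonic Cocycles}\label{S3.1}
Cocycles form a Hilbert space with norm $\|b\|^2=\sum_s\mu(s)\|b(s)\|^2$, and convergence in this norm is pointwise convergence. Since $\pi(s^{-1})b(s)=-b(s^{-1})$ and $\mu$ is symmetric,
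\begin{equation}\label{orth}
\sum_s\mu(s)\langle b(s),\pi(s)\xi-\xi\rangle=-2\Big\langle\sum_s\mu(s)b(s),\xi\Big\rangle .
\end{equation}
Call $b$ \emph{harmonic} if $\sum_s\mu(s)b(s)=0$. By (\ref{orth}), the harmonic cocycles are the orthogonal complement of the coboundaries. So $\overline H^1(G,\pi)\neq0$ exactly when there is a nonzero harmonic cocycle.

The projection of a harmonic cocycle on a closed invariant subspace is again a harmonic cocycle. The closed span of $b(G)$ is invariant and separable, and we may always replace $\cH$ by it. We then say that $b$ \emph{spans}. The space $\cH^A$ of vectors fixed by a normal subgroup $A$ is invariant too. The conclusion of Theorem \ref{T4} thus says that every harmonic cocycle takes its values in $\cH^A$.

\subsection{The Fourier Transform along $A$}\label{S3.2}
Let $A$ be abelian and normal, with dual group $\hat A$. Then $G$ acts on $\hat A$ on the right by $\theta^g(a)=\theta(gag^{-1})$. For separable $\cH$, the spectral theorem gives the following standard model; see \cite{Ma}. There is a quasi-invariant probability $\nu$ on $\hat A$ such that $\cH=\int^\oplus\cH_\theta\,d\nu(\theta)$ and
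\begin{equation}\label{model}
\begin{aligned}
(\pi(a)\xi)(\theta)&=\theta(a)\xi(\theta),&&a\in A,\\
(\pi(g)\xi)(\theta)&=J(\theta,g)^{1/2}\,U(\theta,g)\,\xi(\theta^g),&&g\in G.
\end{aligned}
\end{equation}
Here $U(\theta,g):\cH_{\theta^g}\to\cH_\theta$ is unitary and $J(\theta,g)=d\nu(\theta^g)/d\nu(\theta)$. These formulas extend $\pi$ to all measurable sections, square integrable or not. Write $|\xi|$ for the pointwise norm. For sections $\xi,\xi'$ and a function $\phi\geq0$, a change of variables gives
\begin{equation}\label{change}
\int\phi(\theta^g)\,|\pi(g)\xi|\,|\pi(g)\xi'|\,d\nu=\int\phi\,|\xi|\,|\xi'|\,d\nu .
\end{equation}

\begin{proposition}\label{P1}
Suppose $\cH$ is separable and $\cH^A=0$. For every cocycle $b$ there is a measurable section $v$ with $b(g)=\pi(g)v-v$ for all $g\in G$. If $\cH$ is finite dimensional, $b$ is a coboundary.
\end{proposition}
\begin{proof}
The trivial character has $\nu$-measure zero. For $a,a'\in A$, the equality $b(aa')=b(a'a)$ reads
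$$(\theta(a)-1)\,b(a')(\theta)=(\theta(a')-1)\,b(a)(\theta).$$
Enumerate $A$ and set $v(\theta)=b(a)(\theta)/(\theta(a)-1)$, using the first $a$ with $\theta(a)\neq1$. Then $c(g)=b(g)-\pi(g)v+v$ is a cocycle with values in the measurable sections, and it vanishes on $A$. Hence
$$\pi(a)c(g)=c(ag)=c(g\cdot g^{-1}ag)=c(g)$$
for all $a\in A$, which forces $c(g)=0$. In finite dimensions every section belongs to $\cH$.
\end{proof}

\begin{example}\label{E1}
Take $G=B_d(p)$ and $A=M$. A character of $M$ is determined by the array $w:\Z^{2d}\to\F_p$ with $\theta(\lambda^z)=e^{2\pi iw(z)/p}$. The arrays which occur are exactly those satisfying
$$w(i,j+1)=w(i,j)+w(i+1,j)$$
in each of the $d$ pairs of coordinates, the others being held fixed. Call them \emph{Pascal arrays}.

Let $\mu$ put mass $\frac14$ at each of $\pm1\in M$, and spread the other half evenly over the $4d$ unit vectors of $\Z^{2d}$. Let $\mathcal P$ be the transition operator of simple random walk $S_n$ on $\Z^{2d}$. The function $f(a,z)=\theta(a)h(z)$ is harmonic exactly when
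$$h(z)=\tfrac12\mathcal Ph(z)+\tfrac12\cos\left(\tfrac{2\pi w(z)}{p}\right)h(z).$$
The right side has the form of the matrices in \cite{BDHMW}. Solving for $h(z)$ and iterating gives, for bounded $h$,
\begin{equation}\label{killed}
|h(z)|\leq\|h\|_\infty\,E_z\prod_{n\geq0}\left(2-\cos\tfrac{2\pi w(S_n)}{p}\right)^{-1}.
\end{equation}
So the walk is killed with a probability bounded away from zero at each visit to the support of $w$. If it almost surely makes infinitely many visits, $\theta$ does not survive.
\end{example}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}\label{S3.3}
Let $G$ be Liouville, with $\mu$ as in the definition. Let $b$ be a harmonic cocycle which spans, and let $\overline G$ be the image of $G$ in the group of affine isometries of $\cH$. Both $\pi$ and $b$ pass to $\overline G$, and $b$ is harmonic for the image of $\mu$. Bounded harmonic functions on $\overline G$ are constant, so no nontrivial character of an abelian normal subgroup survives. Since $b$ spans, Theorem \ref{T4} gives:
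\begin{equation}\label{transl}
\text{every abelian normal subgroup of $\overline G$ consists of translations.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1}]
If $\pi(g)=1$ and $b(g)\neq0$, then $b$ is not a limit of coboundaries, because they all vanish at $g$. This is one direction of (a).

Now suppose $G$ fails $\HFD$. Take a nonzero harmonic cocycle $b$ which spans a weakly mixing representation. Every cocycle of a finite group is a coboundary, so $\overline G$ is infinite. It therefore has a nontrivial solvable normal subgroup. The last nontrivial term $A$ of the derived series of that subgroup is abelian and normal in $\overline G$. By (\ref{transl}) it consists of translations, which proves (a).

On $A$ the map $b$ is a homomorphism, and $\pi(g)b(a)=b(gag^{-1})$. If $G$ has finite Hirsch length, $A$ has finite torsion-free rank. Then $b(A)$ spans a nonzero finite dimensional invariant subspace, contrary to weak mixing. This proves (b).

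For finite abelian $F$, the group $F\wr\Z^2$ has Hirsch length two and is Liouville by Section \ref{S2.2}, so (b) applies. For general finite $F$, it shares a Cayley graph with $(\Z/|F|\Z)\wr\Z^2$, and (S1) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Suppose $\Sigma$ is finite. Let $b$ be a harmonic cocycle which spans a weakly mixing representation. The projection of $b$ on $\cH'=(\cH^N)^\perp$ spans $\cH'$. Let $\overline N$ be the image of $N$ in the corresponding action. By (\ref{transl}), the center of $\overline N$ consists of translations. A translation which commutes with $\overline N$ is by an $N$-fixed vector, so this center is trivial. As $\overline N$ is nilpotent, it is trivial, and hence $\cH'=0$.

Thus $\pi$ is trivial on $N$, and $b$ induces a $\Z[Q]$-module map $N/[N,N]\to\cH$. For $n\in N$, the vector $b(n)$ is killed by the annihilator of $N/[N,N]$, so its spectral measure on $\hat Q$ is carried by $\Sigma$. It is therefore a finite sum of eigenvectors of $G_0$, and its $G$-orbit spans a finite dimensional space. Weak mixing gives $b(n)=0$. Now $b$ passes to the virtually abelian group $G/N$, and $b=0$ by Theorem \ref{T1}(b).

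Suppose instead that $\Sigma$ is infinite. It is a real algebraic set, so it is uncountable. Hence for some $z\in G_0$ the set $\{\chi\in\Sigma:\chi(z)\neq1\}$ carries a probability $\sigma$ without atoms. The representation $(\pi(g)\xi)(\chi)=\chi(g)\xi(\chi)$ of $G_0$ on $L^2(\sigma)$ is weakly mixing.

Present the module $N/[N,N]$ by generators $n_1,\dots,n_r$ and a finite matrix $T$ over $\Z[Q]$ whose rows are the relations. The $r\times r$ minors of $T$ annihilate the module, so $\chi(T)$ has rank less than $r$ for $\chi\in\Sigma$. Choose a unit null vector of $\chi(T)$ measurably in $\chi$. It defines a homomorphism $\ell_\chi:N\to\mathbb C$ with
$$\ell_\chi(gng^{-1})=\chi(g)\ell_\chi(n),\qquad\sum_i|\ell_\chi(n_i)|^2=1.$$
Set $b(g)(\chi)=\ell_\chi([z,g])$, where $[z,g]=zgz^{-1}g^{-1}$. This is bounded in $\chi$ for each $g$. It is a cocycle because $[z,gh]=[z,g]\,g[z,h]g^{-1}$. Since $b(n_i)(\chi)=(\chi(z)-1)\ell_\chi(n_i)$, some $n_i$ acts as a nonzero translation. So $G_0$ fails $\HFD$, and by (S1) so does $G$.
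\end{proof}

\begin{example}\label{E2}
For $L(2)$ the annihilator contains $2$, so $\Sigma$ is empty. For $\Z\wr\Z$, the set $\Sigma$ is the whole circle. Baumslag's group \cite{Ba1}
$$\Z[x^{\pm1},(1+x)^{-1}]\rtimes\Z^2$$
is finitely presented, torsion-free and Liouville. It contains $\Z\wr\Z$, so its Hirsch length is infinite. Here $\Sigma$ consists of the two solutions of $|x|=|1+x|=1$, and the group has $\HFD$.
\end{example}

\subsection{Proof of Theorem \ref{T3}}\label{S3.4}
Define $\alpha\in(1,2)$ by $p^\alpha=p(p+1)/2$. Condition (\ref{threshold}) is the same as $d\alpha>2d-2$. Equality cannot hold, since it would make $p+1$ a divisor of $2p$. From now on $|z|$ is the maximum norm on $\Z^{2d}$. For $d\geq2$, the Green function $\Gamma(z)=\sum_nP_0\{S_n=z\}$ lies between two positive multiples of $(1+|z|)^{2-2d}$; see \cite{LL}.

Suppose $d\alpha>2d-2$. Proposition \ref{P3} below shows that the walk visits the support of every nonzero Pascal array infinitely often. By (\ref{killed}), no nontrivial character of $M$ survives. Let $b$ be a harmonic cocycle which spans a weakly mixing representation. By Theorem \ref{T4}, $M$ acts by translations. It is a torsion group, so it acts trivially. Then $b$ passes to $\Z^{2d}$ and vanishes by Theorem \ref{T1}(b).

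Suppose $d\alpha<2d-2$, so that $d\geq2$. Let $X$ be the space of nonzero Pascal arrays on $\Z^2$, and put $X_z=\{w\in X:w(z)\neq0\}$. Proposition \ref{P4} below gives a translation invariant $\sigma$-finite measure $\tau$ on $X$ with
\begin{equation}\label{thin}
\tau(X_0)=1,\qquad\sum_{|z|\leq r}\tau(X_0\cap X_z)\leq Cr^\alpha\quad(r\geq1).
\end{equation}
A point $\omega=(w_1,\dots,w_d)\in X^d$ gives the nonzero Pascal array $\prod_lw_l(i_l,j_l)$, and so a nontrivial character $\theta_\omega$ of $M$. Define a representation of $B_d(p)$ on $L^2(X^d,\tau^d)$ by
$$(\pi(a,z)\xi)(\omega)=\theta_\omega(a)\,\xi(\omega(\cdot+z)).$$
It has no nonzero $M$-fixed vector. Let $\phi$ be the indicator of $X_0^d$, and set $b(g)=\pi(g)\mathbf 1-\mathbf 1$. Then $b$ vanishes on $\Z^{2d}$, and at the generator $1\in M$ its modulus lies between two positive multiples of $\phi$. So $b$ is a cocycle with values in $L^2$.

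By (\ref{thin}), $\sum_{|z|\leq r}\langle\pi(z)\phi,\phi\rangle\leq C^dr^{d\alpha}$, and the terms are nonnegative. Summing over dyadic shells gives
$$I=\sum_z\Gamma(z)\langle\pi(z)\phi,\phi\rangle<\infty.$$
Let $\mathcal P$ act on $L^2$ through $\pi$. For $0<t<1$ we have $\langle(1-t\mathcal P)^{-1}\phi,\phi\rangle\leq I$. Applying Cauchy--Schwarz and letting $t\to1$,
\begin{equation}\label{hardy}
|\langle\xi,\phi\rangle|^2\leq I\,\langle(1-\mathcal P)\xi,\xi\rangle,\qquad\xi\in L^2.
\end{equation}
Assume that $\pi(g)\xi_n-\xi_n\to b(g)$ for all $g$. Taking for $g$ the unit vectors gives $\langle(1-\mathcal P)\xi_n,\xi_n\rangle\to0$. Taking $g=1\in M$ gives $(\xi_n-\mathbf 1)\phi\to0$ in $L^2$, so $\langle\xi_n,\phi\rangle\to1$. This contradicts (\ref{hardy}).

Hence $\pi$ has a nonzero harmonic cocycle. By Proposition \ref{P1}, its projection on each finite dimensional subrepresentation is a harmonic coboundary, and so is zero. Its values therefore lie in the orthogonal complement of all these subrepresentations, which is weakly mixing. Thus $\HFD$ fails.\qed

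\begin{remark}
Here is why $B_d(p)$ is not Liouville for $d\geq3$. By \cite{KV} it is enough to show that the entropy of $\mu^{*n}$ grows linearly. Replacing $\mu$ by a power of $\frac12(\mu+\delta_{\mathrm{id}})$ multiplies the rate by a positive constant. So we may assume that with probability $\epsilon>0$ a step is drawn uniformly from $\F_p\subset M$. Condition on the times of these steps and on all the other steps. The $M$-coordinate is then uniform on a coset of the span of the $\lambda^z$, over the sites $z$ where uniform steps were made. Elements $\lambda^z$ with distinct $(i_1,\dots,i_d)$ have distinct lowest terms as Laurent series, so they are linearly independent. The entropy is thus at least $\epsilon\log p$ times the expected range before time $n$ of a transient walk on $\Z^d$, and this grows linearly.
\end{remark}

\section{Survival and Killing}\label{S4}
Section \ref{S4.1} proves Theorem \ref{T4}. A harmonic cocycle defines a reversible Markov chain on $\hat A$. A Dirichlet form estimate shows that the cocycle vanishes unless this chain accumulates only a finite amount of energy from some starting point, and we show that such a starting point survives. Sections \ref{S4.2} and \ref{S4.3} bound the size of the killing sets for $B_d(p)$.

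\subsection{Dirichlet Form Arguments}\label{S4.1}
\begin{proof}[Proof of Theorem \ref{T4}]
Let $b\neq0$ be a harmonic cocycle, with $\cH$ separable and $\cH^A=0$. We find a nontrivial character which survives. Take $v$ from Proposition \ref{P1}. Only countably many almost everywhere identities among the sections $\pi(g)v$ are used. Discard a $G$-invariant null set, containing the trivial character, so that they hold everywhere.

\emph{Step 1: a reversible chain.} For $s$ in the support of $\mu$, put
\begin{gather*}
v_s=\pi(s)v,\qquad u=|v|,\qquad u_s=|v_s|,\\
\bar u=\sum_s\mu(s)u_s,\qquad\varepsilon=\sum_s\mu(s)|v_s-v|^2.
\end{gather*}
Then $\int\varepsilon\,d\nu=\|b\|^2$. Harmonicity says that $\sum_s\mu(s)v_s=v$, so
\begin{equation}\label{jensen}
u^2\leq\bar u^2\leq\sum_s\mu(s)u_s^2=u^2+\varepsilon.
\end{equation}
On $Y=\{u>0\}$ define
$$k(\theta,s)=\mu(s)\frac{u_s(\theta)}{\bar u(\theta)},\qquad dm=u\bar u\,d\nu,\qquad W=\frac{\varepsilon}{u\bar u}.$$
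Thus $\int W\,dm\leq\|b\|^2$. Let $K$ be the Markov chain which moves from $\theta$ to $\theta^s$ with probability $k(\theta,s)$. It stays in $Y$, because $u_s(\theta)>0$ exactly when $u(\theta^s)>0$. For a function $\Lambda\geq0$ of two variables, (\ref{change}) with $g=s^{-1}$ gives
$$\int\Lambda(\theta,\theta^s)\,uu_s\,d\nu=\int\Lambda(\theta^{s^{-1}},\theta)\,u_{s^{-1}}u\,d\nu.$$
Since $\mu$ is symmetric, $K$ is reversible with respect to $m$. In particular it is a contraction on $L^1(m)$. For real functions write $\phi^s(\theta)=\phi(\theta^s)$. If $\phi$ is bounded and $\psi\in L^1(m)$, the Dirichlet form is
$$\cE(\phi,\psi)=\frac12\sum_s\mu(s)\int(\phi^s-\phi)(\psi^s-\psi)\,uu_s\,d\nu=\int\phi\,(\psi-K\psi)\,dm.$$

\emph{Step 2: $V=\sum_{n\geq0}K^nW$ is finite somewhere on $Y$.} Suppose not. For $0<t<1$ let $V_t=\sum_nt^nK^nW$. Then $V_t\in L^1(m)$ and $V_t-KV_t\leq W$ almost everywhere. Set $\psi=\min(V_t/4,1)$ on $Y$, and $\psi=0$ elsewhere. The map $x\mapsto\min(x/4,1)$ is nondecreasing and $\frac14$-Lipschitz, so
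\begin{equation}\label{cutoff}
\cE(\psi,\psi)\leq\tfrac14\cE(\psi,V_t)\leq\tfrac14\int W\,dm\leq\tfrac14\|b\|^2.
\end{equation}
The section $\xi=\psi^2v$ lies in $\cH$, since $\int\psi^4u^2\,d\nu\leq\int\psi\,dm<\infty$. Also $\pi(s)\xi=(\psi^s)^2v_s$. Expanding both sides shows that, at each $\theta$,
$$\operatorname{Re}\langle v_s-v,\pi(s)\xi-\xi\rangle=|\psi^sv_s-\psi v|^2-(\psi^s-\psi)^2\operatorname{Re}\langle v_s,v\rangle.$$
Integrate and average over $s$. The left side gives zero by (\ref{orth}). With (\ref{cutoff}), this yields
$$\sum_s\mu(s)\int|\psi^sv_s-\psi v|^2\,d\nu\leq2\cE(\psi,\psi)\leq\tfrac12\|b\|^2.$$
As $t\to1$ we have $\psi\to1$ on $Y$, so $\psi v\to v$ and $\psi^sv_s\to v_s$ pointwise. Fatou's lemma gives $\|b\|^2\leq\frac12\|b\|^2$, a contradiction.

\emph{Step 3: comparison with the random walk.} Fix $\theta\in Y$ with $V(\theta)<\infty$. Let $P$ be the law of the $\mu$-walk $(X_n)$ on $G$ from the identity. Let $\tilde P$ be the law of the chain on $G$, also from the identity, which moves from $g$ to $gs$ with probability $k(\theta^g,s)$. Under $\tilde P$ the characters $\theta^{X_n}$ follow the chain $K$. So, with $W_n=W(\theta^{X_n})$,
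\begin{equation}\label{finite}
\tilde E\sum_nW_n=V(\theta)<\infty.
\end{equation}
By $\log x\leq x-1$ and (\ref{jensen}), the relative entropy of one step satisfies
$$\sum_sk(\cdot,s)\log\frac{u_s}{\bar u}\leq\frac{u^2+\varepsilon}{\bar u^2}-1\leq\frac{\varepsilon}{\bar u^2}\leq W.$$
Let $D_n$ be the density of $\tilde P$ with respect to $P$ on the first $n$ steps. Summing over the steps gives $E(D_n\log D_n)\leq V(\theta)$. The martingale $D_n$ is therefore uniformly integrable, and $\tilde P$ is absolutely continuous with respect to $P$.

\emph{Step 4: $\theta$ survives.} Define $\Phi:G\to\cH_\theta$ by $\Phi(g)=(\pi(g)v)(\theta)$. Put $\eta=\Phi/|\Phi|$ where $\Phi\neq0$, and $\eta=0$ elsewhere. Then $\eta(ag)=\theta(a)\eta(g)$. By (\ref{model}), a single positive multiple of a unitary map carries $v(\theta^g)$ to $\Phi(g)$ and each $v_s(\theta^g)$ to $\Phi(gs)$. Hence, under $\tilde P$, the vectors $\eta_n=\eta(X_n)$ have norm one and
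$$\tilde E(\eta_{n+1}\mid X_0,\dots,X_n)=\frac{\sum_s\mu(s)\Phi(X_ns)}{\sum_s\mu(s)|\Phi(X_ns)|}=\rho_n\eta_n,$$
where $\rho_n=(u/\bar u)(\theta^{X_n})$. The defect $1-\rho_n$ plays the part of the killing probability. By (\ref{jensen}),
$$0\leq1-\rho_n\leq1-\rho_n^2\leq W_n.$$
Write
$$\eta_{n+1}-\eta_n=(\eta_{n+1}-\rho_n\eta_n)-(1-\rho_n)\eta_n.$$
The first terms are martingale differences with conditional second moments $1-\rho_n^2$. By (\ref{finite}) their partial sums form an $L^2$-bounded martingale in a Hilbert space, which converges in norm almost surely. The second terms are almost surely absolutely summable, again by (\ref{finite}). So $\eta_n$ converges to a unit vector $\tilde P$-almost surely. By Step 3, it does so with positive probability under $P$.

For any path in $G$, let $\eta_\infty$ be the limit of $\eta$ along the path if it exists, and zero otherwise. Let $f(g)$ be the expectation of $\eta_\infty$ for the $\mu$-walk started at $g$. Then $f$ is bounded and harmonic, and $f(ag)=\theta(a)f(g)$. By martingale convergence $f(X_n)\to\eta_\infty$ almost surely under $P$, so $f\not\equiv0$. A nonzero coordinate of $f$ shows that $\theta$ survives.
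\end{proof}

\subsection{Lower Bounds on Killing Sets}\label{S4.2}
Recall that $p^\alpha=p(p+1)/2$. We show that no nonzero Pascal array is much thinner than Pascal's triangle mod $p$.

\begin{proposition}\label{P2}
Let $w$ be a Pascal array on $\Z^2$ with $w(0,0)\neq0$, and let $R=p^k$. Then $[-2R,2R]^2$ contains at least $n_R=R^\alpha/(p(k+1))$ points of the support of $w$.
\end{proposition}

\begin{proposition}\label{P3}
Suppose $d\alpha>2d-2$, and let $w$ be a nonzero Pascal array on $\Z^{2d}$. From any starting point, simple random walk almost surely visits the support of $w$ infinitely often.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{P2}]
We first prove the following for $q=p^h$.
\begin{quote}
$(*)$ If a support point $z$ is followed in its row by $q-1$ zeros, then the square $z+(-q,0]\times[0,q)$ contains at least $q^\alpha$ support points.
\end{quote}
Translate $z$ to the origin. For $0\leq i,j<q$, Pascal's rule and the zeros give
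$$w(-i,j)=\sum_{l=0}^i\binom jl w(l-i,0).$$
Let $i_r,j_r,l_r$ denote base $p$ digits. By Lucas' theorem, $\binom jl=\prod_r\binom{j_r}{l_r}$ in $\F_p$. So for fixed $i$, the entry $w(-i,j)$ is a polynomial in $j_{h-1},\dots,j_0$ with lexicographically leading monomial $\prod_rj_r^{i_r}$. Such a polynomial is nonzero at $\prod_r(p-i_r)$ or more points of $\F_p^h$. This follows by induction on $h$, since it has at most $i_{h-1}$ roots in $j_{h-1}$ wherever its leading coefficient in that variable is nonzero. Summing over $i$ gives $(p(p+1)/2)^h=q^\alpha$, which proves $(*)$.

Let $T$ be the part of the support in $[0,2R)\times(-R,0]$. For $z\in T$, let $\gamma(z)$ be the smaller of $R$ and the distance to the next support point on its right. For $-R<j\leq0$, the entry $w(0,0)$ is a linear combination of $w(0,j),\dots,w(|j|,j)$. So row $j$ has a support point with $0\leq i<R$. The values of $\gamma$ in that row add up to at least $R$: either one of them equals $R$, or the successive gaps lead from this point to a column $i\geq2R$. Thus $\sum_{z\in T}\gamma(z)\geq R^2$.

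It follows that for some $q\in\{1,p,\dots,p^k\}$, at least $R^2/(pq(k+1))$ points of $T$ satisfy $q\leq\gamma(z)<pq$. Apply $(*)$ to each of them. Two such points in the same row are at least $q$ apart, so no point of $\Z^2$ lies in more than $q$ of the squares. All the squares lie in $[-2R,2R]^2$. Their union contains at least
$$\frac{R^2q^{\alpha-2}}{p(k+1)}\geq n_R$$
support points.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P3}]
For $d=1$ the walk is recurrent, so let $D=2d\geq4$. Since $d\alpha>D-2$, we can fix $R=p^k\geq2$ so large that
$$\kappa=5^D\,n_R^{-d}\,R^{D-2}<1.$$
Constants below depend only on $p$, $d$ and $R$.

Because $(1+x)^R=1+x^R$ in characteristic $p$, the function $y\mapsto w(z+R^jy)$ is a Pascal array for all $z\in\Z^D$ and $j\geq0$. Apply Proposition \ref{P2} to it in each pair of coordinates in turn. This shows that for every support point $z$, the set $z+R^j\{-2R,\dots,2R\}^D$ contains at least $n_R^d$ support points.

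Fix a support point $z_0$ and an integer $n\geq1$. Put $Z_n=z_0$. For $j=n-1,\dots,0$, choose $Z_j$ uniformly among the support points in $Z_{j+1}+R^j\{-2R,\dots,2R\}^D$. Then $Z_j\in z_0+R^j\Z^D$, and a given value of $Z_j$ can come from at most $5^D$ values of $Z_{j+1}$. So every atom of $Z_j$ has mass at most $(\kappa R^{2-D})^{n-j}$. Also $|Z_0-Z_j|\leq4R^j$. Therefore, for all $y$ and $0\leq j\leq n$,
$$P\{|Z_0-y|\leq R^j\}\leq11^D(\kappa R^{2-D})^{n-j}.$$
Let $\Psi(y)=E\,\Gamma(Z_0-y)$. Splitting according to the size of $|Z_0-y|$ gives
$$\sup_y\Psi(y)\leq C\sum_{j=0}^nR^{j(2-D)}(\kappa R^{2-D})^{n-j}\leq C'R^{n(2-D)}.$$
If $|y-z_0|\leq R^n$, then $|Z_0-y|\leq5R^n$ and so $\Psi(y)\geq cR^{n(2-D)}$.

The function $\Psi$ is harmonic off the support of $w$ and tends to zero at infinity. By optional stopping, the walk from such a $y$ hits the support with probability at least $\Psi(y)/\sup\Psi\geq c/C'$. Since $n$ is arbitrary, this holds for every $y$. The Markov property and L\'evy's zero-one law now give infinitely many visits.
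\end{proof}

\subsection{Thin Killing Sets}\label{S4.3}
It remains to construct the measure used in Section \ref{S3.4}.

\begin{proposition}\label{P4}
There is a translation invariant $\sigma$-finite measure $\tau$ on the space $X$ of nonzero Pascal arrays on $\Z^2$ which satisfies \textup{(\ref{thin})}.
\end{proposition}
\begin{proof}
For $q=p^k\geq3$, set
$$w_q(i,j)=\sum_{t\in\F_q\setminus\{0,-1\}}t^i(1+t)^j.$$
The sum is fixed by the Frobenius map, so it lies in $\F_p$. Thus $w_q$ is a Pascal array, with period $q-1$ in both coordinates. For $1\leq j\leq q-2$ we may include $t=-1$ in the sum, and expanding $(1+t)^j$ gives
$$w_q(-l,j)=-\binom jl,\qquad0\leq l\leq q-2.$$
So $w_q\neq0$, and apart from one row, a period cell has the support of a reflected Pascal triangle mod $p$. By Lucas' theorem, a square of side $p^h$ aligned with the base $p$ grid contains at most $p^{h\alpha}$ nonzero binomial coefficients. Since $\alpha>1$, the exceptional rows only affect the constant. Hence every ball of radius $r$, with $1\leq r\leq q$, contains at most $Cr^\alpha$ support points of $w_q$, where $C$ depends only on $p$.

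Let $\tau_q$ be the sum of the point masses at the translates of $w_q$ by $(\Z/(q-1)\Z)^2$, divided by the number of support points in a period cell. It is translation invariant, $\tau_q(X_z)=1$ for all $z$, and (\ref{thin}) holds for $r\leq q$. The sets $X_z$ are compact and open in the product topology, and they cover $X$. A subsequence of the $\tau_q$ therefore converges vaguely to a translation invariant Radon measure $\tau$ on $X$. Measures of compact open sets pass to the limit, so $\tau$ satisfies (\ref{thin}) for all $r$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ba1} G. Baumslag, A finitely presented metabelian group with a free abelian derived group of infinite rank, \emph{Proc. Amer. Math. Soc.} 35 (1972).
\bibitem{Ba2} G. Baumslag, Subgroups of finitely presented metabelian groups, \emph{J. Austral. Math. Soc.} 16 (1973).
\bibitem{BZ} J. Brieussel and T. Zheng, Shalom's property $\HFD$ and extensions by $\Z$ of locally finite groups, \emph{Israel J. Math.} 230 (2019).
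\bibitem{BDHMW} D. Bump, P. Diaconis, A. Hicks, L. Miclo and H. Widom, An exercise (?) in Fourier analysis on the Heisenberg group, arXiv:1502.04160.
\bibitem{Bu} M. Burger, Kazhdan constants for $SL(3,\Z)$, \emph{J. Reine Angew. Math.} 413 (1991).
\bibitem{CT2} Y. Cornulier and R. Tessera, A characterization of relative Kazhdan property T for semidirect products with abelian groups, \emph{Ergodic Theory Dynam. Systems} 31 (2011).
\bibitem{CT} Y. Cornulier and R. Tessera, On the vanishing of reduced 1-cohomology for Banach representations, \emph{Ann. Inst. Fourier} 70 (2020).
\bibitem{EF} A. Erschler and J. Frisch, Poisson boundary of group extensions, arXiv:2206.11111.
\bibitem{EO} A. Erschler and N. Ozawa, Finite-dimensional representations constructed from random walks, \emph{Comment. Math. Helv.} 93 (2018).
\bibitem{FOT} M. Fukushima, Y. Oshima and M. Takeda, \emph{Dirichlet Forms and Symmetric Markov Processes}, second edition, de Gruyter, 2011.
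\bibitem{Gu} A. Guichardet, Sur la cohomologie des groupes topologiques II, \emph{Bull. Sci. Math.} 96 (1972).
\bibitem{KV} V. Kaimanovich and A. Vershik, Random walks on discrete groups: boundary and entropy, \emph{Ann. Probab.} 11 (1983).
\bibitem{LL} G. Lawler and V. Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.
\bibitem{Le} F. Ledrappier, Un champ markovien peut \^etre d'entropie nulle et m\'elangeant, \emph{C. R. Acad. Sci. Paris} 287 (1978).
\bibitem{Ma} G. Mackey, Unitary representations of group extensions I, \emph{Acta Math.} 99 (1958).
\bibitem{MCJ} J. Massey, D. Costello and J. Justesen, Polynomial weights and code constructions, \emph{IEEE Trans. Inform. Theory} 19 (1973).
\bibitem{Oz} N. Ozawa, A functional analysis proof of Gromov's polynomial growth theorem, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018).
\bibitem{Sh} Y. Shalom, Harmonic analysis, cohomology, and the large-scale geometry of amenable groups, \emph{Acta Math.} 192 (2004).
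\bibitem{Yo} B. Yoshida, Information storage capacity of discrete spin systems, \emph{Ann. Physics} 338 (2013).
\end{thebibliography}
\end{document}
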